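\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[lined,boxed,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Top}{Top}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Online Covering with Submodular and General Norm Objectives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem $\min\{f(x): Ax\ge \one,\ x\ge 0\}$, where $f$ is a monotone norm on $\R^n$ and the rows of the non-negative matrix $A$ are revealed online. For sums of $\ell_q$-norms, Nagarajan and Shen obtained a competitive ratio that is logarithmic in three parameters: the row sparsity $d$ of $A$, the support size of the norms, and the ratio between the entries of $A$. We remove the last two. Our algorithm is deterministic, runs in polynomial time, and has the optimal ratio $O(\log d)$ for every submodular norm. Nagarajan and Shen also asked for the correct ratio for general norms. We show that it is $\sqrt n\cdot 2^{-(\log n)^{1/2+o(1)}}$. In particular, no polylogarithmic ratio is possible. As applications we obtain (i) an $O(p\log d)$ ratio for $\ell_p$-norms of submodular norms and (ii) an $O(\sqrt{\log n}\,\log d)$ ratio for symmetric norms, in which the exponent $1/2$ is best possible.
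\end{abstract}

\section{Introduction}

Many online algorithms begin by solving a fractional covering problem. They maintain a solution to a relaxation whose constraints are revealed one at a time, and they round this solution as it grows. Set cover~\cite{AAABN09} and network design~\cite{AAABN06} are standard examples. For a linear objective the fractional step is fully understood. The best competitive ratio is $\Theta(\log d)$, where $d$ is the largest number of variables in a constraint~\cite{BN09,GN14}.

Azar et al.~\cite{A16} extended this theory to convex objectives with monotone gradients. Nagarajan and Shen~\cite{NS17} then treated sums of $\ell_q$-norms, whose gradients are not monotone. Their ratio is logarithmic, but unlike the linear bound it depends on the magnitudes of the coefficients and on the number of variables in each norm. Later work has reached further classes of norms, including all symmetric norms~\cite{KMS24,KMPS25,KMPS26}.

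In this paper we show that the linear bound $O(\log d)$ holds for all sums of $\ell_q$-norms. The only property of the objective that we need is submodularity. For smooth functions this says that the mixed second derivatives are non-positive, which is the opposite of the sign required in~\cite{A16}.

We then turn to the question, posed in~\cite{NS17}, of the correct ratio for an arbitrary norm. Kesselheim, Molinaro and Singla~\cite{KMS24} likewise asked for guarantees that depend only on the dimension $n$. The best lower bound we are aware of is polylogarithmic in $n$~\cite{ACP14}. We prove that the answer is slightly less than $\sqrt n$.

\subsection{Our Results and Techniques}

The problem is
\begin{equation}\label{eq:cover}
\min\{f(x)\,:\,Ax\ge\one,\ x\in\R^n_+\}.
\end{equation}
The monotone norm $f$ is known in advance. The rows of $A\ge0$ arrive one by one, and each must be satisfied on arrival by increasing $x$. Throughout, $d$ is the maximum number of non-zero entries in a row. The objectives of~\cite{NS17} are
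\begin{equation}\label{eq:sum}
f(x)=\sum_{e}c_e\|x(S_e)\|_{q_e},\qquad c_e\ge 0,\quad S_e\subseteq[n],\quad q_e\ge1.
\end{equation}
The ratio proved there is $O(\log d+\log\max_e|S_e|+\log\rho)$, where $\rho$ is the ratio of the largest to the smallest non-zero entry of $A$.

Following~\cite{PRS23}, call $f$ \emph{submodular} if $f(x\vee y)+f(x\wedge y)\le f(x)+f(y)$ for all $x,y\ge0$. Here $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. This class contains every objective~\eqref{eq:sum}, whether or not the sets $S_e$ overlap. It also contains Top-$k$ norms, ordered norms, Lov\'asz extension norms, and all sums of these.

\begin{theorem}\label{thm:main}
For every monotone submodular norm $f$, and in particular for every objective~\eqref{eq:sum}, there is a deterministic $O(\log d)$-competitive algorithm for~\eqref{eq:cover}. It runs in polynomial time given an oracle for the values of $f$.
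\end{theorem}

This is optimal already for linear objectives~\cite{BN09}. Our second result concerns $R(n)$, the best competitive ratio that can be guaranteed for every monotone norm on $\R^n$.

\begin{theorem}\label{thm:general}
We have
\[
\sqrt n\cdot 2^{-O(\sqrt{\log n\,\log\log n})}\ \le\ R(n)\ \le\ \sqrt n\cdot 2^{-\Omega(\sqrt{\log n})}.
\]
The lower bound holds for randomized algorithms against an oblivious adversary, with $0/1$ constraints and $d=n^{o(1)}$. The upper bound is attained by a deterministic algorithm.
\end{theorem}

Thus $R(n)=n^{1/2-o(1)}$, and the $o(1)$ term cannot be replaced by a polylogarithmic factor. A gap of $\sqrt{\log\log n}$ remains in the lower-order exponent. The algorithm behind the upper bound is not efficient.

\paragraph*{Limitations of previous approaches.}
The analysis in~\cite{NS17} builds a dual solution that only increases, so it also solves the dual packing problem online. No such analysis can prove Theorem~\ref{thm:main}. For packing, the term $\log\rho$ is necessary~\cite{BN09}, and so is some dependence on $|S_e|$. To see the latter, take $f=\|\cdot\|_2$ and the constraints $x_1\ge1,x_2\ge1,\dots$, so that $d=\rho=1$. An $\alpha$-competitive dual solution satisfies $\|y\|_2\le1$ and $y_1+\dots+y_m\ge\sqrt m/\alpha$ for all $m\le n$. Hardy's inequality then gives $\alpha=\Omega(\sqrt{\log n})$. Theorem~\ref{thm:main} therefore concerns only the covering half of the theorem in~\cite{NS17}.

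A second approach is to approximate $f$ by a norm of which some power has monotone gradients~\cite{KMS24}. That loses logarithmic factors for symmetric norms, and the same paper shows that general norms have no good approximation of this kind.

\paragraph*{Our approach.}
The algorithm for Theorem~\ref{thm:main} is a discrete form of the multiplicative update of~\cite{A16,NS17}. We analyze it without a dual. Let $x^*$ be an optimal solution. For each of $O(\log d)$ scales $\lambda$, we measure the cost spent on coordinates that are still below $\lambda x^*$. Submodularity bounds this cost by $\lambda f(x^*)$. The update rule ensures that these costs, weighted by $1/\lambda$, pay for the whole solution.

For the lower bound in Theorem~\ref{thm:general}, the constraints are the leaves of a tree. Every node has a hidden bit, which is revealed only after the leaves below it have been served. A constraint has one variable for each guess of the bits above its leaf, and the norm charges for guesses that are wrong in every bit. To keep the optimum small, each variable must also record the bits revealed earlier. Recording them exactly needs too many variables, so we record short polynomial fingerprints.

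For the upper bound we pass to a martingale inequality, as in~\cite{KMPS26}. Cauchy--Schwarz gives $\sqrt n$ up to logarithmic factors. We rule out near-equality using a separation lemma from learning theory.

\paragraph*{Applications.}
The analysis of Theorem~\ref{thm:main} gives two further results.

\textbf{Nested norms.} For an $\ell_p$-norm of submodular norms we obtain the ratio $O(p\log d)$. This includes $\ell_p$-norms of $\ell_q$-norms, where the bound of~\cite{KMS24} has an additional factor for the inner norms and the square of a logarithm that depends on the coefficients. See Theorem~\ref{thm:nested}.

\textbf{Symmetric norms.} We obtain the ratio $O(\sqrt{\log n}\,\log d)$, improving on $O(\log n\log d)$~\cite{KMPS26}. We also show that no smaller power of $\log n$ suffices. See Theorem~\ref{thm:sym}.

\subsection{Related Work}

The closest recent work is by Kesselheim, Molinaro, Patton and Singla~\cite{KMPS26}. For fractional set cover, that is, for $0/1$ matrices $A$, they prove the ratio $O(\log d)$ for Orlicz norms and Lov\'asz extension norms, and $O(\log n\log d)$ for symmetric norms. They use the minimax theorem and follow the posterior mean of the optimal solution, which shows that an algorithm exists but does not give an efficient one. Lemma~\ref{lem:minimax} is a version of their reduction. Integral algorithms for norm objectives appear in~\cite{KMPS25}.

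Submodular norms were introduced by Patton, Russo and Singla~\cite{PRS23}, who applied them to facility location and stochastic probing. Koufogiannakis and Young~\cite{KY13} gave a $d$-competitive algorithm for submodular costs under arbitrary covering constraints.

Our lower bound starts from the tree adversaries for mixed packing and covering~\cite{ABFP13,ACP14}. The idea of nesting a small example to get a polynomial gap is borrowed from Qiu's work on martingales in iterated $L_p(L_q)$ spaces~\cite{Q12}. Lemma~\ref{lem:separate} is due to Alon, Hanneke, Holzman and Moran~\cite{AHHM21}, and extends Yannakakis's separation of cliques from independent sets~\cite{Y91}. The embedding in Theorem~\ref{thm:sym} follows the classical idea of placing an unconditional basis inside a symmetric one~\cite{L72}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $O(\log d)$ means $O(\log 2d)$. We write $\ee_i$ for the $i$th unit vector. A norm is \emph{monotone} if $f(x)\le f(y)$ whenever $|x|\le|y|$ coordinatewise. If~\eqref{eq:sum} has a variable of zero cost, every constraint containing it can be satisfied for free. So we may assume that~\eqref{eq:sum} is a norm.

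For a monotone norm $f$, let
\[
K=\{x\ge0:f(x)\le1\},\qquad K^\circ=\{y\ge0:\ip{y}{x}\le1\text{ for all }x\in K\}.
\]
Then $f(x)=\max_{y\in K^\circ}\ip yx$ for $x\ge0$. If $f(\ee_i)=1$ for all $i$, both sets lie in $[0,1]^n$.

\paragraph{Submodular norms.}
We recall why the examples we use are submodular. The numbers $\|x\|_q^q$ and $\|y\|_q^q$ lie between $\|x\wedge y\|_q^q$ and $\|x\vee y\|_q^q$, and the two pairs have the same sum. Concavity of $t^{1/q}$ shows that $\|\cdot\|_q$ is submodular, and $q=\infty$ follows by taking a limit. Restricting to $S_e$ and forming non-negative combinations preserves the property. The sum of the $k$ largest coordinates is
\[
\Top_k(x)=\int_0^\infty\min\big\{k,\,|\{i:x_i>t\}|\big\}\,dt,
\]
which is submodular because each integrand is.

A \emph{step} increases a single coordinate $i$. It is \emph{below $z$} if the new value of that coordinate is at most $z_i$. Submodularity enters our proofs only through the next lemma.

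\begin{lemma}\label{lem:trunc}
Let $F:\R^n_+\to\R_+$ be monotone and submodular, and let $z\ge0$. In any sequence of steps, the steps below $z$ increase $F$ by at most $F(z)$ in total.
\end{lemma}
\begin{proof}
Let a step below $z$ lead from $x$ to $x'$. The vectors $x$ and $x'\wedge z$ have maximum $x'$ and minimum $x\wedge z$. Hence
\[
F(x')-F(x)\le F(x'\wedge z)-F(x\wedge z).
\]
The quantity $F(x\wedge z)$ never decreases and stays in $[0,F(z)]$, so the right-hand sides sum to at most $F(z)$.
\end{proof}

\paragraph{Euclidean approximation.}
For every monotone norm $g$ on $\R^k$ there are weights $w_j>0$ such that
\begin{equation}\label{eq:john}
g(y)\le\Big(\sum_j w_jy_j^2\Big)^{1/2}\le\sqrt k\,g(y)\qquad\text{for all }y.
\end{equation}
This is John's theorem. The John ellipsoid is unique, hence invariant under sign changes, hence aligned with the axes.

\section{Algorithm and analysis}\label{sec:algo}

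We describe the algorithm for any continuous monotone cost $\varphi:\R^n_+\to\R_+$ that vanishes exactly at $0$. Theorem~\ref{thm:main} uses $\varphi=f$. The algorithm starts from $x=0$ and does not need to know $d$.

\medskip
\begin{algorithm}[H]
On arrival of the $k$th constraint $\sum_i a_ix_i\ge1$, let $I=\{i:a_i>0\}$ and $d_k=|I|$\;
Set $\eta=\min_{i\in I}\varphi\big(\ee_i/(d_ka_i)\big)$ and $\eps=\eta/(16d_k^2k^2)$\;
\While{$\sum_ia_ix_i<1$}{
 \ForEach{$i\in I$ in turn}{
  Set $w_i=a_ix_i+1/d_k$\;
  \eIf{$\varphi\big(x+(w_i/a_i)\ee_i\big)-\varphi(x)\le2\eps w_i$}
  {increase $x_i$ by $w_i/a_i$ (a \emph{full step})\;}
  {increase $x_i$ by less than $w_i/a_i$, so that $\varphi$ rises by an amount in $[\eps w_i,2\eps w_i]$\;}
 }
}
\caption{Online covering with cost $\varphi$\label{alg}}
\end{algorithm}
\medskip

A \emph{round} is one iteration of the while loop. It is \emph{regular} if it contains no full step. In every round $1\le\sum_iw_i<2$. So every round costs at most $4\eps$, and a regular round costs at least $\eps$.

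Let $x^*$ be any solution satisfying all the constraints, and let $\bar x$ be the final solution of the algorithm.

\begin{lemma}\label{lem:irregular}
Algorithm~\ref{alg} terminates on each constraint. The rounds that are not regular cost at most $\varphi(x^*)$ in total.
\end{lemma}
\begin{proof}
A full step doubles $w_i$, and $1/d_k\le w_i<2$ before any step. So constraint $k$ causes at most $2+\log d_k\le2d_k$ full steps in each coordinate, and at most $2d_k^2$ rounds that are not regular. These cost at most $8d_k^2\eps=\eta/(2k^2)$. Some $i\in I$ has $x_i^*\ge1/(d_ka_i)$, so $\eta\le\varphi(x^*)$. Summing over $k$ gives the cost bound.

Every step ends with $x_i\le2w_i/a_i<4/a_i$. Thus $\varphi(x)$ stays bounded, and there are only finitely many regular rounds.
\end{proof}

Let $C(z)$ be the total increase of $\varphi$ in the steps below $z$, and let
\[
\Lambda=\{8,4,2,1,\tfrac12,\dots,2^{-\lceil\log d\rceil}\}.
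\]

\begin{lemma}\label{lem:scales}
$\displaystyle\varphi(\bar x)\le\varphi(x^*)+64\sum_{\lambda\in\Lambda}\frac{C(\lambda x^*)}{\lambda}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:irregular}, it suffices to show that each regular round contributes at least $\eps/16$ to the sum. Let the round start at $x$ and end at $x'$. Call $i\in I$ \emph{useful} if $a_ix_i^*\ge1/(4d_k)$ and $x_i\le2x_i^*$.

The indices violating the first condition contribute at most $1/4$ to $\sum_ia_ix_i^*$. Those violating the second contribute at most $\frac12\sum_ia_ix_i<\frac12$. Since $\sum_ia_ix_i^*\ge1$,
\begin{equation}\label{eq:useful}
\sum_{i\text{ useful}}\min\{1,a_ix_i^*\}\ge\frac14.
\end{equation}

For useful $i$ we have $x_i'\le2x_i+1/(d_ka_i)\le8x_i^*$. Let $\lambda$ be the least element of $\Lambda$ with $x'_i\le\lambda x_i^*$. If $\lambda=\min\Lambda$, then $\lambda\le1/d\le w_i$. Otherwise $\lambda x_i^*<2x_i'\le4w_i/a_i$. In both cases
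\[
w_i/\lambda\ge\tfrac14\min\{1,a_ix_i^*\}.
\]
The step in coordinate $i$ is below $\lambda x^*$ and costs at least $\eps w_i$. It therefore contributes at least $\frac\eps4\min\{1,a_ix_i^*\}$ to the sum. Now apply~\eqref{eq:useful}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\varphi=f$. Lemma~\ref{lem:trunc} gives $C(\lambda x^*)\le f(\lambda x^*)=\lambda f(x^*)$. By Lemma~\ref{lem:scales},
\[
f(\bar x)\le(1+64|\Lambda|)f(x^*)=O(\log d)\,f(x^*).
\]

For the running time, note that $f$ is $f(\ee_i)$-Lipschitz in coordinate $i$. Let $i$ attain the minimum defining $\eta$, so that $f(\ee_i)=d_ka_i\eta$. In a regular round, the step in coordinate $i$ costs at least $\eps/d_k$. It therefore raises $a_ix_i$ by at least $\eps/(d_k^2\eta)=1/(16d_k^4k^2)$. So constraint $k$ causes $O(d_k^4k^2)$ rounds. In a step that is not full, say in coordinate $j$, the admissible increments contain an interval of length $\eps w_j/f(\ee_j)$. Bisection finds one with $O(1+\log(f(\ee_j)/(\eps a_j)))$ evaluations of $f$.
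\end{proof}

The same two lemmas give an explicit algorithm for an arbitrary monotone norm. Take $\varphi(x)=\sum_jw_jx_j^2$, with the weights from~\eqref{eq:john}. This cost is separable, hence submodular, so $C(\lambda x^*)\le\lambda^2\varphi(x^*)$. As $\sum_{\lambda\in\Lambda}\lambda<16$, we get $\varphi(\bar x)\le1025\,\varphi(x^*)$, and the competitive ratio is at most $33\sqrt n$.

\section{General norms}\label{sec:general}

This section proves Theorem~\ref{thm:general}.

\subsection{The lower bound}

Fix integers $D\ge2$ and $l\ge1$, and put $L=2^l$. Let $\F$ be the field with $L$ elements, linearly ordered in any way. We work with words over $\F$ of length at most $D$, and write $u^j$ for the prefix $u_1\dots u_j$ of $u$. The \emph{elder siblings} of $u_1\dots u_j$ are the words $u_1\dots u_{j-1}a$ with $a<u_j$.

Let $\F'$ be the field with $L^D$ elements, identified with $\F^D$ as a vector space. Let $\bar u\in\F'$ be the word $u$ padded with zeros.

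\paragraph{Fingerprints.}
A \emph{coloring} $\omega$ assigns a bit $\omega(u)$ to each non-empty word. It determines two families of polynomials.
\begin{itemize}
\item For a non-empty word $u$, the coefficients of $P_u^\omega\in\F'[X]$ are the bits of the elder siblings of $u$, in order. Its degree is less than $L$.
\item For $u$ of length $j$ with $1\le j<D$, the values $P^\omega_{u^1}(\bar u),\dots,P^\omega_{u^j}(\bar u)$ form a list of $jD$ elements of $\F$. These are the coefficients of $Q_u^\omega\in\F[X]$. Its degree is less than $D^2$.
\end{itemize}
For $t\in\F^D$ define
\[
h_\omega(t)=\big(Q^\omega_{t^j}(t_{j+1})\big)_{j=1}^{D-1},\qquad y_\omega(t)=\big(\omega(t^j)\big)_{j=1}^D.
\]

\paragraph{The instance.}
There is a variable for each $(t,h,y)\in\F^D\times\F^{D-1}\times\{0,1\}^D$. Define the sets of variables
\[
G_\omega=\{(t,h_\omega(t),y_\omega(t)):t\in\F^D\},\qquad
B_\omega=\{(t,h_\omega(t),\one-y_\omega(t)):t\in\F^D\},
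\]
and the norm
\[
f(x)=\max\Big\{\|x\|_\infty,\ \max_{\omega'}\sum_{v\in B_{\omega'}}|x_v|\Big\}.
\]
The adversary chooses $\omega$ uniformly at random. For each $t\in\F^D$, in lexicographic order, it presents the constraint
\begin{equation}\label{eq:hard}
\sum_{y\in\{0,1\}^D}x_{(t,h_\omega(t),y)}\ge1.
\end{equation}

\begin{lemma}\label{lem:alg-pays}
The final solution of any online algorithm satisfies $\E f(x)\ge L^D/2^D$.
\end{lemma}
\begin{proof}
The constraints up to and including $t$ depend only on the bits of elder siblings of prefixes of words $t'\le t$. No such sibling is a prefix of $t$, since that would imply $t<t'$. So $y_\omega(t)$ is uniform and independent of the solution held just after constraint $t$. By~\eqref{eq:hard}, the variable $(t,h_\omega(t),\one-y_\omega(t))$ then has expected value at least $2^{-D}$. It never decreases afterwards. Summing over $t$ gives $\E\sum_{v\in B_\omega}x_v\ge L^D/2^D$.
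\end{proof}

\begin{lemma}\label{lem:overlap}
$|G_\omega\cap B_{\omega'}|\le D^{2D+2}L^3$ for all colorings $\omega,\omega'$.
\end{lemma}
\begin{proof}
We must count the words $t\in\F^D$ such that $h_\omega(t)=h_{\omega'}(t)$ and the two colorings differ on every non-empty prefix of $t$.

Call a word \emph{clean} if the colorings differ on each of its non-empty prefixes and agree on all elder siblings of these prefixes. The empty word is clean. There is at most one clean word of each length. Indeed, suppose that two clean words $u,v$ first differ in position $i$, with $u_i<v_i$. Then $u^i$ is an elder sibling of $v^i$, and the colorings would have to both differ and agree on it.

For a word $t$ being counted, let $c\le D-1$ be maximal such that $t^c$ is clean. There are at most $DL$ choices for the pair $(c,t^{c+1})$. Fix one, and put $v=t^{c+1}$. If $c=D-1$, then $t$ is determined. Otherwise $v$ is not clean, so the colorings differ on an elder sibling of $v$. Hence $P=P_v^\omega-P_v^{\omega'}$ is a non-zero polynomial of degree less than $L$.

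Call a word $u$ with prefix $v$ \emph{bad} if $P(\bar u)=0$. There are fewer than $L$ bad words of each length. If $c<j<D$ and $t^j$ is not bad, then $Q^\omega_{t^j}\ne Q^{\omega'}_{t^j}$. The condition $h_\omega(t)=h_{\omega'}(t)$ then leaves fewer than $D^2$ choices for $t_{j+1}$.

So at most $D^{2D}$ of the words $t$ have no bad proper prefix. Any other $t$ is specified by the length $j$ of its longest bad proper prefix, that prefix, the letter $t_{j+1}$, and the remaining letters. This gives at most $(D-1)\cdot L\cdot L\cdot D^{2D}$ choices. The total is at most $DL\cdot DL^2D^{2D}$.
\end{proof}

The indicator of $G_\omega$ satisfies every constraint~\eqref{eq:hard}, and Lemma~\ref{lem:overlap} bounds its cost. With Lemma~\ref{lem:alg-pays}, every algorithm has competitive ratio at least
\[
\frac{L^D}{2^D\,D^{2D+2}\,L^3}.
\]
Given a large $n$, choose $D=\lceil\sqrt{\log n/\log\log n}\,\rceil$ and $l=\lfloor(\log n)/(2D)\rfloor-1$. The number of variables is $L^{2D-1}2^D\le n$, and we add unused variables to reach $n$. We have $L^D\ge4^{-D}\sqrt n$, while both $l$ and $D\log D$ are $O(\sqrt{\log n\log\log n})$. Finally $d=2^D=n^{o(1)}$. This proves the lower bound.

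\subsection{The upper bound}

Rescale the variables so that $f(\ee_i)=1$ for all $i$. Maxima of vectors are taken coordinatewise. The first step is the posterior-matching reduction of~\cite{KMPS26}, in a form that allows arbitrary coefficients.

\begin{lemma}\label{lem:minimax}
Suppose that $\E f(\max_tX_t)\le\Gamma$ for every martingale $(X_t)$ on a finite probability space with values in $K$. Then~\eqref{eq:cover} has a deterministic $O(\Gamma)$-competitive algorithm.
\end{lemma}
\begin{proof}
It suffices to pay at most $2\Gamma$ under the promise that the optimum is at most $1$. To remove the promise, start a rescaled copy whenever the optimum passes a power of $2$, and add the solutions of all the copies.

Let $S_0=2K\cap\frac1n\mathbb{Z}^n$. Rounding up a feasible point of $K$ gives a feasible point of $S_0$. As constraints arrive, the set of feasible points of $S_0$ therefore passes through a chain $S_0\supsetneq S_1\supsetneq\cdots$ of non-empty sets. A \emph{strategy} $p$ assigns to each such chain $(S_0,\dots,S_t)$ a point of $\conv S_t$. This point satisfies all constraints seen so far. The algorithm holds the maximum of the points chosen up to now.

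There are finitely many chains. The strategies form a compact convex set, and the cost on each chain is convex and continuous in $p$. By the minimax theorem, it suffices to find a strategy of expected cost at most $2\Gamma$ against each distribution on chains. Let $X$ be a point of the last set of the random chain, and take $p(S_0,\dots,S_t)=\E[X\mid S_0,\dots,S_t]$. This lies in $\conv S_t$ and is a martingale with values in $2K$.
\end{proof}

We will reduce the martingale inequality to a statement about sets. Let $s\ge1$, and let $\cG,\cB$ be non-empty families of subsets of $[n]$, closed under taking subsets, such that
\begin{equation}\label{eq:cross}
|G\cap B|\le s\qquad\text{for all }G\in\cG,\ B\in\cB.
\end{equation}
We identify sets with their indicator vectors. The next lemma is the quasipolynomial Sauer--Shelah--Perles lemma of~\cite{AHHM21}. We include its short proof.

\begin{lemma}[\cite{AHHM21}]\label{lem:separate}
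There is a family $\cC$ of subsets of $[n]$, with $\log|\cC|\le s\log^2(n+1)$, such that for all disjoint $G\in\cG$ and $B\in\cB$ some $Z\in\cC$ contains $G$ and is disjoint from $B$.
\end{lemma}
\begin{proof}
Let $\cP$ be the set of disjoint pairs $(G,B)\in\cG\times\cB$. Say that $\cQ\subseteq\cP$ \emph{shatters} $S$ if for every $S'\subseteq S$ some $(G,B)\in\cQ$ has $S'\subseteq G$ and $S\setminus S'\subseteq B$. Let $\nu(\cQ)$ be the number of shattered sets. By~\eqref{eq:cross} these have size at most $s$, so $1\le\nu(\cQ)\le(n+1)^s$ for non-empty $\cQ$.

For an element $i$, let $\cQ_1$ and $\cQ_0$ consist of the pairs in $\cQ$ with $i\in G$ and $i\in B$, respectively. A set shattered by either of them omits $i$. If both shatter $S$, then $\cQ$ shatters $S\cup\{i\}$. Hence $\nu(\cQ_0)+\nu(\cQ_1)\le\nu(\cQ)$.

Given $(G,B)$, start with $\cQ=\cP$ and scan $i=1,\dots,n$. Guess that $i\in Z$ exactly when $\nu(\cQ_1)\ge\nu(\cQ_0)$. If this excludes an element of $G$ or includes an element of $B$, reverse the guess and replace $\cQ$ by whichever of $\cQ_0,\cQ_1$ contains $(G,B)$. Each reversal at least halves $\nu(\cQ)$. So there are at most $s\log(n+1)$ reversals, and their positions determine $Z$.
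\end{proof}

It is convenient to use the filtration $(\cF_t)_{t\ge0}$ of a Brownian motion, in which every martingale has a continuous version. Any finite filtration embeds in it at the integer times: generate step $t$ from the increment on $[t-1,t]$.

For $\cF_\infty$-measurable random points $g\in\conv\cG$ and $b\in\conv\cB$, write $g_t=\E[g\mid\cF_t]$ and $b_t=\E[b\mid\cF_t]$. Define
\[
N(\delta)=\sup_{g,b}\ \E\,\big|\{i:\ g_{t,i}\,b_{t,i}\ge\delta\text{ for some }t\}\big|.
\]
By the strong Markov property, $N(\delta)$ also bounds the conditional expectation of this count from any finite stopping time onwards.

\begin{lemma}\label{lem:heavy}
There is an absolute constant $c_0$ such that $N(2^{-k})\le(c_0\,s\,2^k\log^2n)^{k+1}$ for all integers $k\ge0$ and $n\ge2$.
\end{lemma}
\begin{proof}
Since $N(\delta)=0$ for $\delta>1$, it suffices to prove that for $\delta\le1$,
\begin{equation}\label{eq:recursion}
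N(\delta)\le O(\delta^{-1}s\log^2n)\cdot\max\{1,N(2\delta)\}.
\end{equation}
Fix $g$ and $b$. Using extra randomness, draw $G\in\cG$ and $B\in\cB$ whose conditional means given $\cF_\infty$ are $g$ and $b$. Let $Z\in\cC$ separate $G\setminus B$ from $B$ as in Lemma~\ref{lem:separate}. For $z\in\cC$ define the continuous martingales
\[
\pi_t(z)=\Pr[Z=z\mid\cF_t],\qquad
u_t^z=\E[\one_{G\setminus B}\one_{Z=z}\mid\cF_t],\qquad
v_t^z=\E[\one_{B}\one_{Z=z}\mid\cF_t].
\]
The vector $u^z_t$ lies in $\pi_t(z)\conv\cG$ and is supported on $z$. The vector $v_t^z$ lies in $\pi_t(z)\conv\cB$ and is supported outside $z$.

\smallskip\noindent\textbf{Increasing the product.}
Let $\tau_i$ be the first time at which $g_{t,i}b_{t,i}\ge\delta$. By Doob's inequality and~\eqref{eq:cross}, the expected number of $i$ for which $\Pr[i\in G\cap B\mid\cF_t]$ ever reaches $\delta/8$ is at most $8s/\delta$. Call any other $i$ with $\tau_i<\infty$ \emph{good}.

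For $\tau_i<\infty$ and $\pi_{\tau_i}(z)\pi_{\tau_i}(z')>0$, put
\[
W_i^{z,z'}=\frac{u^z_{\tau_i,i}\,v^{z'}_{\tau_i,i}}{\pi_{\tau_i}(z)\,\pi_{\tau_i}(z')}\in[0,1].
\]
Suppose that $i$ is good and that $z,z'$ are drawn independently from $\pi_{\tau_i}$. Then $W_i^{z,z'}$ has mean at least $7\delta/8$. It is non-zero only if $i\in z\setminus z'$, which has probability at most $1/4$. So it is at least $3\delta$ with probability at least $7\delta/8-3\delta/4=\delta/8$. Therefore
\begin{equation}\label{eq:good}
\frac\delta8\,\big|\{i\text{ good}\}\big|\ \le\ \sum_{z,z'}\ \sum_{i:\,W_i^{z,z'}\ge3\delta}\pi_{\tau_i}(z)\,\pi_{\tau_i}(z').
\end{equation}

\smallskip\noindent\textbf{One epoch.}
Let $\theta=(3/2)^{1/8}$, and discard every $z$ with $\pi_0(z)=0$. The \emph{checkpoints} of $z$ are time $0$ and then, repeatedly, the first time at which $\pi_t(z)$ equals $\theta^{\pm1}$ times its value at the previous checkpoint. For a pair $(z,z')$, the checkpoints of $z$ and $z'$ together cut time into \emph{epochs} $[\sigma,\sigma')$. By continuity, these cover all times at which $\pi_t(z)\pi_t(z')>0$.

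On $[\sigma,\sigma']$, both $\pi_t(z)/\pi_\sigma(z)$ and $\pi_t(z')/\pi_\sigma(z')$ lie in $[\theta^{-2},\theta^2]$. Hence
\[
\hat g=\frac{u^z_{\sigma'}}{\theta^2\pi_\sigma(z)}\in\conv\cG,\qquad
\hat b=\frac{v^{z'}_{\sigma'}}{\theta^2\pi_\sigma(z')}\in\conv\cB.
\]
If $\tau_i\in[\sigma,\sigma')$ and $W_i^{z,z'}\ge3\delta$, then $\hat g_{\tau_i,i}\,\hat b_{\tau_i,i}\ge3\delta\theta^{-8}=2\delta$. Given $\cF_\sigma$, the expected number of such $i$ is at most $N(2\delta)$. Since $\theta^4\le2$, the conditional expected contribution of this epoch to the right side of~\eqref{eq:good} is at most $2\pi_\sigma(z)\pi_\sigma(z')N(2\delta)$.

\smallskip\noindent\textbf{Summing over epochs.}
Every epoch starts at a checkpoint of $z$ or of $z'$, and $\pi_\sigma$ sums to one. So the right side of~\eqref{eq:good} has expectation at most $4N(2\delta)H$, where
\[
H=\sum_z\E\sum_{\sigma\text{ a checkpoint of }z}\pi_\sigma(z).
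\]
Fix $z$. Let $0=\sigma_0<\sigma_1<\cdots$ be its checkpoints, with $\sigma_j=\infty$ once they run out, and put $p_j=\pi_{\sigma_j}(z)$. Since $(p_j)$ is a martingale,
\[
\E[p_j\ln p_j]-\E[p_{j-1}\ln p_{j-1}]=\E\big[p_j\ln(p_j/p_{j-1})-p_j+p_{j-1}\big].
\]
The last bracket is non-negative. When $\sigma_j<\infty$ we have $p_j/p_{j-1}=\theta^{\pm1}$, so the bracket is at least $c_1p_j$ for an absolute constant $c_1>0$. Summing over $j$ and using $p_j\ln p_j\le0$ gives
\[
\sum_{j\ge1}\E[p_j\one_{\sigma_j<\infty}]\le c_1^{-1}p_0\ln(1/p_0).
\]
Summing over $z$ gives $H\le1+c_1^{-1}\ln|\cC|=O(s\log^2n)$. Thus $N(\delta)\le8s/\delta+32HN(2\delta)/\delta$, which proves~\eqref{eq:recursion}.
\end{proof}

For the rest of the section let $n$ be large, and put
\[
k=\lfloor\tfrac14\sqrt{\log n}\rfloor,\qquad\delta=2^{-k},\qquad\Delta=\{1,\tfrac12,\dots,2^{-\lceil\log n\rceil}\}.
\]

\begin{lemma}\label{lem:sets}
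Let $G\in\cG$ and $B\in\cB$ be random sets on a finite probability space with a filtration $(\cF_t)$, and let $g_{t,i}=\Pr[i\in G\mid\cF_t]$. Then
\[
\E\sum_{i\in B}\max_tg_{t,i}=O\big(s\sqrt{\delta n}\,\log n\big).
\]
\end{lemma}
\begin{proof}
Let $b_{t,i}=\Pr[i\in B\mid\cF_t]$. We have $\max_tg_{t,i}\le\frac1n+\sum_{p\in\Delta}2p\,\one[\max_tg_{t,i}\ge p]$. Fix $p\in\Delta$. Let $\tau_i$ be the first time at which $g_{t,i}\ge p$, or the last time if there is none. Put $\xi_i=g_{\tau_i,i}b_{\tau_i,i}$. Then
\[
p\Pr\big[i\in B\text{ and }\max_tg_{t,i}\ge p\big]\le\E\,\xi_i,
\]
so it suffices to show that $\sum_i\E\,\xi_i=O(s\sqrt{\delta n})$.

Applying~\eqref{eq:cross} to independent copies of $G$ and $B$ gives $\sum_i\Pr[i\in G]\Pr[i\in B]\le s$. By Cauchy--Schwarz and optional stopping,
\[
\sum_i\E\sqrt{\xi_i}\le\sum_i\sqrt{\Pr[i\in G]\Pr[i\in B]}\le\sqrt{sn}.
\]
If $s\ge1/\delta$ we are done, because $\xi_i\le\sqrt{\xi_i}$ and $\sqrt{sn}\le s\sqrt{\delta n}$. If $s<1/\delta$, split according to whether $\xi_i<\delta$. Lemma~\ref{lem:heavy} gives
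\[
\sum_i\E\,\xi_i\le\sqrt{\delta sn}+N(\delta)\le s\sqrt{\delta n}+(c_04^k\log^2n)^{k+1}.
\]
The last term is $n^{1/8+o(1)}$, which is $O(\sqrt{\delta n})$.
\end{proof}

To finish, let $(X_t)$ be a martingale as in Lemma~\ref{lem:minimax}, with final value $X$, and let $M=\max_tX_t$. Choose a random $Y\in K^\circ$ with $f(M)=\ip YM$. For $\alpha,\beta\in\Delta$ put
\[
G^\alpha=\{i:\alpha/2<X_i\le\alpha\},\qquad B^\beta=\{i:\beta/2<Y_i\le\beta\}.
\]
The coordinates of $X$ and $Y$ outside these sets are at most $1/n$, and all coordinates of $M$ and $Y$ are at most $1$. Hence
\[
f(M)\le2+\sum_{\alpha,\beta\in\Delta}\alpha\beta\sum_{i\in B^\beta}\max_t\Pr[i\in G^\alpha\mid\cF_t].
\]
Any realization of $X$ and any realization of $Y$ have inner product at most $1$. So the realizations of $G^\alpha$ and $B^\beta$, together with their subsets, satisfy~\eqref{eq:cross} with $s=4/(\alpha\beta)$. Lemma~\ref{lem:sets} now yields
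\[
\E f(M)=O(\sqrt{\delta n}\,\log^3n)=\sqrt n\cdot2^{-\Omega(\sqrt{\log n})}.
\]
With Lemma~\ref{lem:minimax}, this completes the proof of Theorem~\ref{thm:general}.

\section{Applications}

\subsection{Nested Norms}

Let $F_1,\dots,F_r$ be monotone submodular seminorms on $\R^n$, with arbitrary supports. We consider a norm of the form $f(x)=\|(F_1(x),\dots,F_r(x))\|_p$, which need not be submodular.

\begin{theorem}\label{thm:nested}
For every such norm there is a deterministic $O(\min\{p,\log2r\}\cdot\log d)$-competitive algorithm.
\end{theorem}

When the $F_j$ are linear and $p\le\log r$, there is a lower bound of $\Omega(p\log(d/\log r))$ for deterministic algorithms~\cite{ACP14}. So the theorem is essentially tight.

\begin{proof}
Replacing $p$ by $\min\{p,\log2r\}$ changes $f$ by a factor of at most $2$. Run Algorithm~\ref{alg} with $\varphi=f^p=\sum_jF_j^p$. By convexity of $t^p$, a step from $x$ to $x'$ raises $\varphi$ by at most
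\[
\sum_jpF_j(\bar x)^{p-1}\big(F_j(x')-F_j(x)\big).
\]
Apply Lemma~\ref{lem:trunc} to each $F_j$, and then H\"older's inequality:
\[
C(z)\le p\sum_jF_j(\bar x)^{p-1}F_j(z)\le p\,f(\bar x)^{p-1}f(z).
\]
Lemma~\ref{lem:scales} gives $f(\bar x)^p\le f(x^*)^p+64p|\Lambda|\,f(\bar x)^{p-1}f(x^*)$. It follows that $f(\bar x)\le(1+64p|\Lambda|)f(x^*)$.
\end{proof}

\subsection{Symmetric Norms}

A norm is \emph{symmetric} if it is invariant under permutations of the coordinates. Both parts of the next theorem compare such a norm with a general norm in about $\log n$ dimensions.

\begin{theorem}\label{thm:sym}
Every monotone symmetric norm on $\R^n$ admits a deterministic $O(\sqrt{\log n}\,\log d)$-competitive algorithm. For some such norms, every randomized algorithm has ratio at least $(\log n)^{1/2-o(1)}$, even when $d=(\log n)^{o(1)}$.
\end{theorem}
\begin{proof}
\textbf{Upper bound.}
Let $J=\lfloor\log n\rfloor$ and $T(x)=(\Top_{2^j}(x))_{j=0}^J$. For $y\in\R^{J+1}$ define
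\[
g(y)=\min\{f(u):\ u_1\ge\dots\ge u_n\ge0,\ T(u)\ge|y|\}.
\]
Since $T$ is linear on sorted vectors, $g$ is a monotone norm. Sorting $x$ shows that $g(T(x))\le f(x)$ for $x\ge0$.

Conversely, suppose that $T(u)\ge T(x)$. For $2^j\le k<2^{j+1}$ we have
\[
\Top_k(x)\le2\Top_{2^j}(x)\le2\Top_{2^j}(u)\le2\Top_k(u).
\]
So $2u$ weakly majorizes $x$, and $f(x)\le2f(u)$ by Ky Fan's dominance theorem. Thus $f(x)\le2g(T(x))$.

By~\eqref{eq:john}, $f$ is within a factor $2\sqrt{J+1}$ of a norm $\big(\sum_jw_j\Top_{2^j}(x)^2\big)^{1/2}$. Apply Theorem~\ref{thm:nested} to this norm with $p=2$.

\smallskip\noindent\textbf{Lower bound.}
Let $k$ be maximal with $2k^{2k}\le n$, so that $k=\Theta(\log n/\log\log n)$. Let $g$ be the norm on $\R^k$ constructed for the lower bound in Theorem~\ref{thm:general}, and let $K^\circ$ be its dual ball. Note that $g(\ee_i)=1$ for all $i$.

Choose disjoint blocks $I_1,\dots,I_k\subseteq[n]$ with $|I_i|=k^{2i}$, and put $u_i=k^{-i}\one_{I_i}$. Define the monotone symmetric norm
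\[
f(x)=\max_{y\in K^\circ}\ \max_{\Pi}\ \sum_iy_i\ip{\Pi u_i}{|x|},
\]
where $\Pi$ ranges over the permutation matrices. For $x\ge0$, taking $\Pi$ to be the identity gives $f(x)\ge g(\ip{u_1}x,\dots,\ip{u_k}x)$. Also $\ip{\Pi u_i}{u_j}\le k^{-|i-j|}$, so for $\xi\ge0$,
\[
f\Big(\sum_j\xi_ju_j\Big)\le g(\xi)+\|\xi\|_\infty\sum_{i\ne j}k^{-|i-j|}\le5g(\xi).
\]

Replace each constraint $\sum_ia_i\xi_i\ge1$ of the hard instance for $g$ by the family
\[
\sum_ia_ik^ix_{c_i}\ge1\qquad\text{for all }(c_1,\dots,c_k)\in I_1\times\dots\times I_k.
\]
The sparsity is still $k^{o(1)}$. If $\xi$ is feasible for the old constraint, then $\sum_j\xi_ju_j$ is feasible for the new ones. If $x$ is feasible for the new ones, averaging them shows that $\xi_i=\ip{u_i}x$ is feasible for the old one. An $\alpha$-competitive algorithm for $f$ therefore gives a $5\alpha$-competitive algorithm for $g$. By Theorem~\ref{thm:general}, $\alpha\ge k^{1/2-o(1)}=(\log n)^{1/2-o(1)}$.
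\end{proof}

\end{document}
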